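\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\Zpbar}{\overline{\mathbf{Z}}_p}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\lie}{\mathfrak{g}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{main}{Theorem}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\title[Crystalline representations and $p$-adic lattices]
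{On the automorphy of two-dimensional crystalline representations
for $p$-adic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in each weight $k\geq 3$, every $a_p\in\Zpbar$ is a Hecke
eigenvalue for some cocompact lattice of $\SL_2(\Qp)$. Over any $p$-adic
field, an unramified locally algebraic representation of non-trivial weight
has an invariant norm if and only if it is automorphic for a cocompact
lattice.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Fix a prime $p$, an integer $k\geq2$ and an element $a_p\in\Zpbar$, and put
\[ \Pi_{k,a_p}=\Big(\mathrm{ind}_{\GL_2(\Zp)\Qp^\times}^{\GL_2(\Qp)}
\Sym^{k-2}\Big)\Big/(T_p-a_p) \]
as in \cite{Br}. When $\val(a_p)>0$, the $p$-adic Langlands correspondence
matches a completion $\Pi(V_{k,a_p})$ of this representation with the
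crystalline representation $V_{k,a_p}$ of Hodge--Tate weights $0,k-1$ and
Frobenius trace $a_p$. This is what allows one to compute the reduction of
$V_{k,a_p}$ in \cite{BB05}.

By a \emph{lattice} of $\SL_2(\Qp)$ we mean a torsion-free discrete
cocompact subgroup $\Gamma$. Let $S_k(\Gamma)$ be the finite-dimensional
space of $\Gamma$-equivariant functions $\xi$ from the vertices of the
Bruhat--Tits tree to $\Sym^{k-2}\Qpbar^2$. It carries the operators
\[ (T\xi)(v)=\sum_{v'\sim v}\xi(v')\qquad\text{and}\qquad
T_p=p^{(k-2)/2}\,T . \]
The spectrum of $T_p$ is stable under change of sign and is contained in
$\Zpbar$. If $\Gamma$ is a congruence subgroup of a definite quaternion
algebra over $\mathbf{Q}$, the elements of $S_k(\Gamma)$ correspond to
classical modular forms of weight $k$. For any $\Gamma$, an eigenvector with
eigenvalue $a_p$ realises $\Pi_{k,a_p}$ in the bounded functions on
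$\Gamma\backslash\GL_2(\Qp)$, and so gives it an invariant norm. We want to
know which $\Pi_{k,a_p}$ are automorphic in this sense.

The use of automorphic forms to produce invariant norms goes back to Breuil
and Emerton. Sorensen obtained in this way the discrete series case of the
conjecture of Breuil and Schneider (\cite{BS}, \cite{So}). For principal
series, arithmetic lattices give only countably many eigenvalues. The other
norms are obtained from $(\varphi,\Gamma)$-modules (\cite{BB10}), by a local
analysis on the tree (\cite{Vi}), or by a passage to the limit over
arithmetic groups (\cite{CEG}). We prove here that, once non-arithmetic
lattices are allowed, no limit is needed: an invariant norm exists only if
there is an automorphic form to account for it.

To state this for a finite extension $F$ of $\Qp$, let $\pi_a$ denote the
quotient by $T-a$ of the space of finitely supported functions on the vertices
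of the tree of $\SL_2(F)$. A \emph{weight} is a representation
$W=\bigotimes_{\sigma:F\to\Qpbar}\Sym^{n_\sigma}$ of $\SL_2(F)$, and
$S_W(\Gamma)$ is defined like $S_k(\Gamma)$.

\begin{main}
Let $p$ be any prime.
\begin{enumerate}
\item For $F=\Qp$:
\begin{enumerate}
\item given finitely many pairs $(k,a_p)$ with $k\geq3$ and $a_p\in\Zpbar$,
there is a lattice $\Gamma$ of $\SL_2(\Qp)$ such that, for each pair, $a_p$
is an eigenvalue of $T_p$ on $S_k(\Gamma)$;
\item for each of these pairs with $\val(a_p)>0$ and $a_p^2\neq4p^{k-1}$,
the Banach representation $\Pi(V_{k,a_p})$ embeds in the space of continuous
functions on $\Gamma\backslash\GL_2(\Qp)/p^{\ZZ}$.
\end{enumerate}
\item For arbitrary $F$, and finitely many pairs $(W,a)$ with $W$ a
non-trivial weight and $a\in\Qpbar$, the following are equivalent:
\begin{enumerate}
\item each $W\otimes\pi_a$ has an $\SL_2(F)$-invariant norm;
\item there is a lattice $\Gamma$ of $\SL_2(F)$ such that, for each pair,
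$a$ is an eigenvalue of $T$ on $S_W(\Gamma)$.
\end{enumerate}
\end{enumerate}
\end{main}

See Corollaries \ref{cor1} and \ref{cor2}. Part (1) follows from part (2)
and from the known existence of norms over $\Qp$. The trivial weight has to be
excluded, since the eigenvalues on $S_2(\Gamma)$ are those of a finite graph.
Our lattices are in general not arithmetic. In particular, the theorem does not
decide which $V_{k,a_p}$ occur in the cohomology of algebraic varieties, and we
do not settle that question.

The statement is reminiscent of Colin de Verdi\`ere's theorem on Laplacians
with a prescribed finite part of their spectrum (\cite{CV}), and the proof
follows the pattern of the closing lemmas of dynamics. A norm gives bounded
eigenfunctions on the tree. From these it is easy to build a finite graph
carrying an eigenfunction modulo $p^n$. We then deform the lattice, with one
parameter in $\mathfrak{sl}_2(F)$ for each edge, and apply Hensel's lemma. The
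difficulty is that the graph grows with $n$ and has many other approximate
eigenfunctions, whereas we need a right inverse of the linearised equation whose
norm does not depend on $n$. In \S2 we use the skew field of fractions of a free
group algebra to reduce the obstructions to a negligible proportion. In \S3 we
remove the remaining ones by cutting and regluing edges.

\section{Background and notation}

From now on $F$ is a finite extension of $\Qp$, with uniformiser $\varpi$ and
residue field of order $q$. We put $G=\SL_2(F)$ and
$\lie=\mathfrak{sl}_2(F)$, the latter viewed as a Lie algebra over $\Qp$. The
tree $\TT$ has two $G$-orbits of vertices, called even and odd. An edge is
written $e=(x,y)$ with $x$ even. The \emph{star} of a vertex consists of that
vertex and its $q+1$ neighbours.

\subsection{Bounded eigenfunctions}\label{setting}

Let $W$ be a finite-dimensional algebraic representation over $\Qp$ of
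$\mathrm{Res}_{F/\Qp}\SL_2$ with no trivial constituent, and let
$a\in\mathrm{End}_G(W)$. Write $a^*$ for the transpose of $a$ on the dual $W^*$.
Choose norms $|\cdot|_v$ on $W$, indexed by the vertices and with values in
$p^{\ZZ}\cup\{0\}$, such that $|\gamma w|_{\gamma v}=|w|_v$ for $\gamma\in G$.
Give $W^*$ the dual norms. Choose in the same way norms $|\cdot|_e$ on $\lie$,
such that $\exp(Y)$ is defined and fixes $e$ when $|Y|_e\leq1$. For a function
$\xi$ on the vertices we put $\|\xi\|=\sup_v|\xi(v)|_v$, and similarly for
functions on edges. Let
\[ \BB=\{\xi:\TT\to W \ ;\ T\xi=a\xi,\ \|\xi\|\leq1\}. \]
Up to and including Theorem \ref{exact}, we make the following hypotheses.
\begin{enumerate}
\item[(H1)] Every finitely supported function $\TT\to W^*$ which is orthogonal
to $\BB$ has the form $(T-a^*)g$ with $g$ finitely supported.
\item[(H2)] $W$ is generated by one vector under the action of $G$ and $a$.
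\end{enumerate}
For a finite subtree $S$, let $A_S$ be the finite free $\Zp$-module of
restrictions to $S$ of elements of $\BB$. We write $A_e$ when $S$ is an edge $e$,
and $A_v$ when $S$ is the star of $v$. A vertex is \emph{interior} to $S$ if
its star lies in $S$.

\begin{lemm}\label{local}
The space $A_S[1/p]$ consists of all the functions $S\to W$ which satisfy
$T\xi=a\xi$ at the interior vertices. In particular $A_e$ is open in $W^2$, and
the rank of $A_S$ for a ball $S$ depends only on its radius.
\end{lemm}

\begin{proof}
By (H1) and duality, it suffices to show that if $g$ is finitely supported and
$(T-a^*)g$ is supported in $S$, then $g$ is supported on interior vertices.
If not, choose a non-interior vertex $v$ with $g(v)\neq0$, as far from $S$ as
possible. It has a neighbour $v'$ further from $S$, and then
$((T-a^*)g)(v')=g(v)\neq0$, which is absurd.
\end{proof}

\subsection{Graphs and deformations of lattices}

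Lattices of $G$ exist, act freely on $\TT$, and are free groups of finite rank
(\cite[II.1.5]{Se}). Fix one, $\Gamma_0$, and let
$X_0=\Gamma_0\backslash\TT$. A \emph{constant} is a number depending only on the
choices made so far. The letter $C$ denotes a constant which may change from line
to line, and the notation $O(\cdot)$ refers to such constants.

A \emph{graph} is a finite covering $X$ of $X_0$, not necessarily connected.
The representations $W$, $W^*$ and $\lie$ define local systems on $X_0$, and so
on $X$. A function on $X$ with values in $W$ assigns to each vertex an element of
the fibre at that vertex. On a component $\Gamma\backslash\TT$, it is the same as
a $\Gamma$-equivariant function on $\TT$, and all local formulas are written on
$\TT$. Since the local systems come from $X_0$, a function on the vertices still
makes sense if we change the way in which the edges above a given edge of $X_0$
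are attached.

Let $Y=(Y_e)$ be a $\lie$-valued function on the edges of $X$ with $\|Y\|\leq1$.
For $x$ even and $y$ odd we put
\[ (T_Y\xi)(x)=\sum_{e=(x,y)}\exp(Y_e)\xi(y),\qquad
(T_Y\xi)(y)=\sum_{e=(x,y)}\exp(-Y_e)\xi(x). \]

\begin{lemm}\label{deform}
Suppose that $T_Y\xi=a\xi$ on $X=\Gamma\backslash\TT$, and let $v_0$ be a vertex
of $\TT$. Then there are a lattice $\Gamma'$ and a $\Gamma'$-equivariant
function $\xi'$ on $\TT$ with $T\xi'=a\xi'$ and $\xi'(v_0)=\xi(v_0)$.
\end{lemm}

\begin{proof}
Define $\theta(v)\in G$ by $\theta(v_0)=1$ and $\theta(y)=\theta(x)\exp(Y_e)$
for $e=(x,y)$. Put $D(v)=\theta(v)v$. As $\exp(Y_e)$ fixes $e$, the map $D$
agrees with $\theta(v)$ on the star of $v$. It is therefore an automorphism of
$\TT$. For $\gamma\in\Gamma$, the function $v\mapsto\theta(\gamma v)\gamma$
satisfies the same recursion as $\theta$. Hence
$\theta(\gamma v)\gamma=\rho(\gamma)\theta(v)$ for a homomorphism
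$\rho:\Gamma\to G$, and $D(\gamma v)=\rho(\gamma)D(v)$. Thus
$\Gamma'=\rho(\Gamma)$ acts freely on $\TT$ with finite quotient, and is a
lattice. The function defined by $\xi'(Dv)=\theta(v)\xi(v)$ has the required
properties.
\end{proof}

\subsection{Group algebras of free groups}\label{free}

Let $\Gamma$ be a free group of finite rank, with a total order invariant under
left and right translations. Let $\OO_\Gamma$ be the ring of series
$\sum c_\gamma\gamma$, with $c_\gamma\in\Zp$, whose support modulo each power of
$p$ is well ordered. By the theorem of Malcev and Neumann, $\OO_\Gamma/p$ is a
skew field. Hence $\KK_\Gamma=\OO_\Gamma[1/p]$ is a skew field, on which the norm
$\sup|c_\gamma|$ is multiplicative. If $\Gamma'$ has finite index in $\Gamma$ and
carries the induced order, then
\begin{equation}\label{cosets}
\KK_\Gamma=\bigoplus_{\gamma\in\Gamma'\backslash\Gamma}\KK_{\Gamma'}\,\gamma .
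\end{equation}

Let $E$ be a commutative field. A square matrix of size $d$ over $E[\Gamma]$ is
\emph{full} if it is not the product of a $d\times(d-1)$ matrix and a
$(d-1)\times d$ matrix. We use the following results.
\begin{enumerate}
\item[(i)] The ring obtained from $E[\Gamma]$ by universally inverting the full
matrices is a skew field (\cite[Chapter 7]{Co}).
\item[(ii)] Let $\mathcal{D}\supset E[\Gamma]$ be a skew field. Suppose that for
every subgroup $H$, representatives of the cosets $H\gamma$ are linearly
independent over the skew subfield generated by $E[H]$. Then full matrices are
invertible over $\mathcal{D}$ (\cite{Hu}, \cite{Le}).
\item[(iii)] A full matrix over $\Fp[\Gamma]$ is invertible over the Ore skew
field of $\Fp[Q]$, where $Q$ is the quotient of $\Gamma$ by any sufficiently deep
term of its lower central series (\cite{JZ}).
\item[(iv)] For such a $Q$, let $Q_i$ be a decreasing sequence of normal
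subgroups of finite index with trivial intersection. A matrix over $\Fp[Q]$ which
is invertible over the Ore skew field has corank $o([Q:Q_i])$ on $\Fp[Q/Q_i]$
(\cite{LLS}).
\end{enumerate}
By looking at supports, one sees that (ii) applies to $\OO_\Gamma/p$ with
$E=\Fp$, and to $\KK_\Gamma$ with $E=\Qp$.

Let $M:P\to P'$ be a map of finite free $\Zp$-modules. It has
$\mathrm{rank}(P)$ elementary divisors, some of which may be zero. Let $d_c(M)$
be the number of those which do not divide $p^c$. Then
\begin{equation}\label{length}
\text{the image of $\ker(M\bmod p^{j+c})$ in $P/p^j$ has length at most
$j\,d_c(M)$.}
\end{equation}

\begin{prop}\label{approx}
Let $M:P\to P'$ be a map of finite free left $\Zp[\Gamma]$-modules such that
$\|Mg\|\geq p^{-c}\|g\|$ for all $g\in\KK_\Gamma\otimes P$. For every $\delta>0$,
there is a normal subgroup $\Gamma'$ of finite index such that the induced map on
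$\Gamma'$-coinvariants satisfies $d_c(M_{\Gamma'})\leq\delta[\Gamma:\Gamma']$.
\end{prop}

\begin{proof}
Let $R=\ZZ/p^{c+1}$. Let $U$ be obtained from $R[\Gamma]$ by universally
inverting the matrices which are full modulo $p$. By (i), $U/p$ is a skew field.
So every element of $U$ is a unit times a power of $p$, and $M$ can be
diagonalised over $U$ by row and column operations. By (ii), $U$ maps to
$\OO_\Gamma/p^{c+1}$. The hypothesis then shows that there are
$\mathrm{rank}(P)$ diagonal entries dividing $p^c$. Hence there is a map $M'$
over $U$ with $M'\circ M=p^c$.

There are countably many matrices over $\Fp[\Gamma]$. By (iii) and (iv), we can
therefore choose normal subgroups $\Gamma_i$, of finite index $N_i$, such that
every full matrix has corank $o(N_i)$ on $\Fp[\Gamma/\Gamma_i]$. Let $U'$ be the
quotient of $\prod_i\mathrm{M}_{N_i}(R)$ by the two-sided ideal of sequences whose
images have length $o(N_i)$. The regular representations give a map
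$R[\Gamma]\to U'$. A square matrix over $R$ of corank $d$ modulo $p$ differs from
an invertible one by a matrix whose image has $d$ generators. So this map extends
to $U$.

We obtain maps $M'_i$ over $R$ such that the image of
$M'_i\circ M_{\Gamma_i}-p^c$ has length $o(N_i)$. This image contains
$p^c\ker(M_{\Gamma_i}\bmod p^{c+1})$, whose length is $d_c(M_{\Gamma_i})$.
\end{proof}

\section{Construction of the lattice: approximate eigenfunctions}

In this section we build graphs carrying an eigenfunction modulo $p^n$, and we
study the linearisation of the equation $T_Y\xi=a\xi$ at such a function. It is
essential that the constants do not depend on $n$ or on the graph.

\subsection{Labelled graphs}

Fix an integer $n\geq1$, the \emph{level}. A \emph{vertex label} is a vertex $v$
of $X_0$ together with an element of $A_v/p^n$. An \emph{edge label} is an edge
$e$ of $X_0$ together with an element of $A_e/p^n$. There are finitely many of
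each. By restriction, a vertex label $s$ gives an edge label $s_e$ for each edge
$e$ at its vertex. A \emph{labelling} of a graph $X$ assigns to each vertex a
label based at its image in $X_0$, in such a way that the two ends of each edge
give it the same label.

Given a labelling, we lift the label of each vertex $v$ to $A_v$ and call
$\xi(v)$ the value of this lift at the centre of the star. On the star of $v$, the
function $\xi$ is within $p^{-n}$ of any lift of the label of $v$. Hence
\begin{equation}\label{error}
\|\xi\|\leq1\qquad\text{and}\qquad\|(T-a)\xi\|=O(p^{-n}).
\end{equation}
A labelled graph always comes with such a function $\xi$.

\begin{lemm}\label{periodic}
Let $S$ be a finite subtree. There is a subgroup $\Gamma_1$ of finite index in
$\Gamma_0$ such that $S$ embeds in $X_1=\Gamma_1\backslash\TT$, and such that for
every $\zeta\in\BB$, some labelling of $X_1$ gives each vertex of $S$ the label
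defined by $\zeta$.
\end{lemm}

\begin{proof}
Choose $v_0$ and $R\geq 1$ with $S\subset B(v_0,R-1)$. We build a graph $X$ whose
vertices above $v\in X_0$ are the elements of $A_{B(v,R)}/p^n$. For $e=(x,y)$, the
groups $A_{B(x,R)}/p^n$ and $A_{B(y,R)}/p^n$ have the same order by Lemma
\ref{local}, and both surject onto $A_{B(x,R)\cap B(y,R)}/p^n$. We may therefore
choose a bijection between them compatible with these surjections, and we use it
to define the edges above $e$. Restriction to stars gives a labelling of $X$.

Given $\zeta$, lift $\TT\to X_0$ to $X$ by sending $v_0$ to the class of $\zeta$.
If $v\in S$, its star lies in $B(v',R)$ for every $v'$ between $v_0$ and $v$. So
the image of $v$ has the label defined by $\zeta$. There are finitely many lifts
$\TT\to X$, and each is invariant under a subgroup of finite index. Take
$\Gamma_1$ in the intersection of these subgroups, and small enough for $S$ to
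embed, which is possible because $\Gamma_0$ is residually finite.
\end{proof}

\subsection{The linearised equation}

For $e=(x,y)$, and functions $\xi$ and $g$ on the ends of $e$ with values in $W$
and $W^*$, define $J_e(\xi,g)\in\lie^*$ by
\[ J_e(\xi,g)(Y)=\langle g(x),Y\xi(y)\rangle-\langle g(y),Y\xi(x)\rangle . \]
The derivative at $(0,0)$ of $(\eta,Y)\mapsto(T_Y-a)(\xi+\eta)$ has as its
transpose the map
\begin{equation}\label{transpose}
g\longmapsto\big((T-a^*)g,\ (J_e(\xi,g))_e\big).
\end{equation}

This map can have a kernel for formal reasons, for instance in odd weight. Let
$\NN$ be the space of pairs $\lambda=(\lambda^+,\lambda^-)$ of linear maps
$W\to W^*$ such that
\begin{equation}\label{null}
\lambda^-a=a^*\lambda^+,\qquad\lambda^+a=a^*\lambda^-,\qquad
\langle\lambda^+w,Yw'\rangle=\langle\lambda^-w',Yw\rangle
\end{equation}
for all $w,w'\in W$ and $Y\in\lie$. We write $\lambda\xi$ for the function equal
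to $\lambda^+\xi$ at even vertices and to $\lambda^-\xi$ at odd vertices. The
next lemma shows that this makes sense on any graph. By (\ref{null}) we have
\begin{equation}\label{nullsol}
J_e(\xi,\lambda\xi)=0\qquad\text{and}\qquad
\|(T-a^*)\lambda\xi\|\leq C\,|\lambda|\,\|(T-a)\xi\|.
\end{equation}

\begin{lemm}\label{riemann}
If $\lambda\in\NN$, then $\lambda^+$ and $\lambda^-$ are $G$-equivariant and
$\langle\lambda^-w',w\rangle=-\langle\lambda^+w,w'\rangle$. Moreover, for every
graph and all $\xi$ and $Y$,
\[ \sum_v\big\langle(\lambda\xi)(v),\,((T_Y-a)\xi)(v)\big\rangle=0 . \]
\end{lemm}

\begin{proof}
Let $W_1,W_2$ be non-trivial weights. We first show that if
$A,B\in\mathrm{Hom}(W_1,W_2)$ satisfy $AY=YB$ for all $Y\in\lie$, then $A=B$. Such
pairs form a representation of $G$, on which both projections are injective
because $\lie W_1=W_1$ and $W_2^{\lie}=0$. By the Clebsch--Gordan formula,
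$\mathrm{Hom}(W_1,W_2)$ is multiplicity free. On an irreducible summand we thus
have $A=\mu B$ for a scalar $\mu\neq0$. Then $YB=\mu BY$, and computing $[Y,Y']B$
in two ways gives $\mu^2B[Y,Y']=\mu B[Y,Y']$. Hence $\mu=1$.

The third relation in (\ref{null}) reads $Y\lambda^+=-{}^t\lambda^-Y$. Extending
scalars and arguing block by block, we get $\lambda^+=-{}^t\lambda^-$, and this
map is equivariant. It follows that the two terms contributed to the sum by an
edge cancel. The term contributed by an even vertex vanishes since
\[ \langle\lambda^+w,aw\rangle=\langle\lambda^-aw,w\rangle
=-\langle\lambda^+w,aw\rangle, \]
and the same holds at an odd vertex.
\end{proof}

We now show that an approximate element of the kernel of (\ref{transpose}),
whose values on an edge depend only on the label of that edge, comes from $\NN$.
In the next lemma, $\approx$ means equality up to $O(p^{-m})$. Since $n\geq m$, we
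do not distinguish a label from its lifts.

\begin{lemm}\label{rule}
Let $n\geq m$. Suppose given, for each edge label $t$, a $W^*$-valued function
$\phi(t)$ of norm at most $1$ on the ends of the edge. Suppose that for each
vertex label $s$ there is a function $g$ on the star such that
$(T-a^*)g\approx0$ at the centre, and such that for each edge $e$ of the star
\[ g|_e\approx\phi(s_e)\qquad\text{and}\qquad J_e(s,g)\approx0 . \]
Then there are elements $\lambda_t\in\NN$ with $|\lambda_t|\leq C$ such that
$\phi(t)\approx\lambda_t\,t$, and such that
$\lambda_{s_e}\approx\lambda_{s_{e'}}$ for all $s,e,e'$.
\end{lemm}

\begin{proof}
Call a vector of $W$ small if it lies in a ball of suitable constant radius; we
shrink this radius finitely many times. Fix a label $s$ at a vertex $v$, and let
$e_0,\dots,e_q$ be the edges at $v$. For small $\eta,\eta'$, add $\eta$ to the
value of $s_{e_i}$ at $v$, and add $\eta'$ to its value at the other end. By Lemma
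\ref{local} the result is an edge label. Let $P_i(\eta,\eta')$ and
$Q_i(\eta,\eta')$ be the values of its image under $\phi$, at $v$ and at the other
end respectively. If $\eta,\eta_0,\dots,\eta_q$ are small and
$\sum\eta_i=a\eta$, Lemma \ref{local} allows us to add them to $s$. The hypothesis
then gives
\begin{equation}\label{functional}
P_i(\eta,\eta_i)\approx P_0(\eta,\eta_0)\quad\text{for all }i,\qquad
\sum_iQ_i(\eta,\eta_i)\approx a^*P_0(\eta,\eta_0).
\end{equation}

Since $q+1\geq3$, we can choose $\eta$ and any two of the $\eta_i$ freely. So
$P_i(\eta,\eta')\approx P(\eta)$ for a function $P$ independent of $i$. The label
$s_{e_i}$ also extends to a label at the other end of $e_i$, and the same argument
there gives $Q_i(\eta,\eta')\approx Q_i(\eta')$.

Put $\mu_i=Q_i-Q_i(0)$. Taking $\eta=0$ in (\ref{functional}), we find that
$\mu_i(\eta_i)+\mu_j(\eta_j)+\mu_l(\eta_l)\approx0$ whenever $i,j,l$ are distinct
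and $\eta_i+\eta_j+\eta_l=0$. Hence all the $\mu_i$ agree and are additive, up to
$\approx$. They are also bounded, so they are close to the linear map $\mu$ which
agrees with $\mu_0$ on a $\Zp$-basis of the small vectors, and $|\mu|\leq C$. The
same argument at a neighbour gives $P(\eta)-P(0)\approx\nu\eta$, with $\nu$
linear and $|\nu|\leq C$. The pair $(\nu,\mu)$ is the same for all the edges at
$v$, and up to $\approx$ it is determined by any one of the labels $s_{e_i}$.

Now (\ref{functional}) gives $\mu a\approx a^*\nu$, and its analogue at a
neighbour gives $\nu a\approx a^*\mu$. The mixed difference in $\eta$ and $\eta'$
of the relation $J_{e_i}\approx0$ is
$\langle\nu\eta,Y\eta'\rangle\approx\langle\mu\eta',Y\eta\rangle$. So the pair
$(\nu,\mu)$, ordered according to the parity of $v$, approximately solves the
fixed linear system (\ref{null}). It is therefore close to some $\lambda\in\NN$,
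which we take as $\lambda_t$ for $t=s_{e_i}$.

Finally let $g_0=\phi(t)-\lambda t$. For all small $\tau\in W^2$ we have
$\phi(t+\tau)\approx\lambda(t+\tau)+g_0$. By (\ref{nullsol}) this gives
$J_{e_i}(t+\tau,g_0)\approx0$, so that $J_{e_i}(\tau,g_0)\approx0$. As
$\lie W=W$, we conclude that $g_0\approx0$.
\end{proof}

\subsection{Graphs with many ports}

To \emph{cut} an edge $e=(x,y)$ of a labelled graph is to replace it by two
edges, called \emph{ports}. The even port joins $x$ to a new leaf, which is a copy
of $y$. The odd port joins $y$ to a new leaf, which is a copy of $x$. Both ports
keep the label of $e$. A function $g$ on a cut graph $X$ is a $W^*$-valued
function on the vertices and the leaves. Its \emph{value at a port} is the pair of
its values at the even end and at the odd end of that port. We put
\[ M_Xg=p^{c_0}\big((T-a^*)g,\ (J_e(\xi,g))_e\big), \]
where the first component is taken at the vertices other than the leaves, and the
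second at the uncut edges. The constant $c_0\geq0$ is chosen so that
$\|M_X\|\leq1$, and we regard $M_X$ as a map between unit balls.

The aim of this paragraph is to find cut graphs for which $d_c(M_X)$ is
negligible compared with the number of ports. Let $\mathcal{C}$ be the space of
finitely supported functions $\TT\to W^*$. It is a finite free
$\Qp[\Gamma_0]$-module. The formula
$(\sum c_\gamma\gamma)\otimes g\mapsto\sum c_\gamma\,\gamma g$ identifies
\[ \MM=\KK_{\Gamma_0}\otimes_{\Qp[\Gamma_0]}\mathcal{C} \]
isometrically with a space of bounded functions on $\TT$. By (\ref{cosets}), this
space is unchanged when $\Gamma_0$ is replaced by a subgroup of finite index. This
is why the next lemma gives an estimate valid for all graphs at once.

\begin{lemm}\label{inverse}
The operator $T-a^*$ is bijective on $\MM$, and
$\|g\|\leq C\|(T-a^*)g\|$ for $g\in\MM$.
\end{lemm}

\begin{proof}
By (ii) of \S\ref{free}, it suffices to show that the matrix of $T-a^*$ over
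$\Qp[\Gamma_0]$ is full. Being regular and bipartite, $X_0$ has two disjoint
perfect matchings. Their union is a disjoint union of cycles which passes through
every vertex; orient these cycles. Give an edge the weight $z$ or $z^{-1}$ if it is
traversed along or against this orientation, and the weight $1$ if it is on no
cycle. This defines a homomorphism $\Qp[\Gamma_0]\to\Qp(z)$. In a suitable basis
the image of $T-a^*$ is $zB_1+B_0+z^{-1}B_{-1}$, where $B_1$ is a block
permutation matrix with invertible blocks. Its determinant is non-zero, so the
original matrix is full.
\end{proof}

The following lemma allows us to modify an eigenfunction at a distant edge with
almost no effect on a given ball.

\begin{lemm}\label{unip}
Let $f$ be an edge of $\TT$, let $g$ be a $W^*$-valued function on its ends, and
fix a ray starting from $f$. There is $\eta\in\BB$ such that
\begin{enumerate}
\item $|J_f(\eta,g)|\geq\|g\|/C$;
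\item $|\eta(v)|_v\leq C|\varpi|^d$ whenever $d,\rho\geq0$ and $v$ is within
distance $\rho$ of the vertex of the ray at distance $\rho+d$ from $f$.
\end{enumerate}
\end{lemm}

\begin{proof}
There are two $G$-orbits of pairs formed by an edge and an end of $\TT$. We may
therefore fix $f$, and assume that the end of the ray is the one fixed by the
upper triangular matrices. Choose an upper unipotent $u\neq1$ which fixes $f$, and
take $\eta=u\zeta-\zeta$ with $\zeta\in\BB$.

The element $u$ fixes a horoball containing $f$, on which
$\eta(v)=(u-1)\zeta(v)$. A vertex $v$ as in (2) lies at depth at least $d$ in
this horoball. If an upper triangular $\beta\in G$ carries an end of $f$ to $v$,
then $\beta^{-1}u\beta=1+O(|\varpi|^d)$. This proves (2) for every $\zeta$.

Since $A_f$ is open in $W^2$ and all the spaces involved are finite-dimensional,
(1) holds for some $\zeta$ provided that $\lie\,(u-1)W=W$. Complete $n_+=\log u$
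to an $\mathfrak{sl}_2$-triple $(n_+,h,n_-)$. Dually, we must show that if
$w\in W^*$ satisfies $n_+Yw=0$ for all $Y\in\lie$, then $w=0$. Taking $Y=n_-$
shows that $w$ is a sum of lowest weight vectors for the triple. Taking $Y=h$ then
shows that the triple kills $w$. Hence $[n_+,\lie]$, which is a Borel subalgebra of
$\lie$, kills $w$. So $w$ is invariant, and therefore zero.
\end{proof}

\begin{prop}\label{ports}
There are constants $c$ and $n_0$ with the following property. Let $n\geq n_0$,
let $t$ be an edge label of level $n$, and let $\delta>0$. Then there are an
integer $N\geq1$ and a cut graph $X$, obtained from a labelled graph by cutting
$N$ edges with label $t$, such that $d_c(M_X)\leq\delta N$.
\end{prop}

\begin{proof}
Choose an edge $e_0=(x_0,y_0)$ of $\TT$ and $\zeta_0\in\BB$ giving it the label
$t$. Let $B_\rho$ be the set of vertices within distance $\rho$ of $e_0$. Put
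$r=2\dim W$, and choose $0=\rho_0<\rho_1<\dots<\rho_r$ with gaps which are large
in terms of $n$. Let $\Gamma_1$ and $X_1$ be given by Lemma \ref{periodic} for
$S=B_{\rho_r+1}$, and put $\KK=\KK_{\Gamma_1}$. Let $\mathcal{Z}$ be the space of
$g\in\MM$ such that $(T-a^*)g$ is supported on $\Gamma_1x_0\cup\Gamma_1y_0$. By
Lemma \ref{inverse}, it has dimension $r$ over $\KK$.

We first show that the elements of $\mathcal{Z}$ do not decay. Let
$g\in\mathcal{Z}$ have norm $1$. By Lemma \ref{inverse}, after translating $g$ by
an element of $\Gamma_1$, the function $(T-a^*)g$ has norm at least $1/C$ at $x_0$
or at $y_0$. For $\rho\leq\rho_r$ and $\zeta\in\BB$, Green's formula reads
\[ \sum_{v\in\{x_0,y_0\}}\langle((T-a^*)g)(v),\zeta(v)\rangle
=\sum_{\substack{v\in B_\rho,\ v'\notin B_\rho\\ v\sim v'}}
\big(\langle g(v'),\zeta(v)\rangle-\langle g(v),\zeta(v')\rangle\big). \]
As $A_{e_0}$ is open in $W^2$, the left side has absolute value at least $1/C$ for
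some $\zeta$. So $g$ has norm at least $1/C$ on some edge leaving $B_\rho$.

Next we construct, for $j=1,\dots,r$, elements $g_j\in\mathcal{Z}$ and
$\zeta_j\in\BB$, and a $\KK$-linear form $\ell_j$ on $\MM$. Choose
$g_j\in\mathcal{Z}$ of norm $1$ in the common kernel of
$\ell_1,\dots,\ell_{j-1}$. After a translation, it has norm at least $1/C$ on an
edge $f_j$ leaving $B_{\rho_j}$. Apply Lemma \ref{unip} to $f_j$, to $g_j$ and to
a ray passing through $e_0$. Since $\rho_j-\rho_{j-1}$ is large, the resulting
$\eta$ gives the label zero to every edge of $B_{\rho_{j-1}+1}$. For at least one
of the choices $\zeta_j=\zeta_{j-1}$ and $\zeta_j=\zeta_{j-1}+\eta$, there is
$Y_j$ with $|Y_j|_{f_j}\leq1$ and $|J_{f_j}(\zeta_j,g_j)(Y_j)|\geq1/C$. We put
\[ \ell_j(g)=\sum_{\gamma\in\Gamma_1}J_{f_j}(\zeta_j,\gamma^{-1}g)(Y_j)\,\gamma
\ \in\KK . \]
The $r\times r$ matrix $(\ell_i(g_j))$ is triangular. Its entries have norm at
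most $C$, and its diagonal entries have norm at least $1/C$. Hence the $g_j$ form
a basis of $\mathcal{Z}$ and, $r$ being a constant,
\begin{equation}\label{coercive}
\|g\|\leq C\max_j|\ell_j(g)|\qquad\text{for }g\in\mathcal{Z}.
\end{equation}

Now label $X_1$ so as to agree with $\zeta_r$ on $S$. Then $e_0$ has the label
$t$, and $\xi$ is within $p^{-n}$ of $\zeta_j$ on $f_j$. Cut the edges
$\Gamma_1e_0$ of $\TT$. The formula for $M_X$ defines a map $M$ of finite free
$\Zp[\Gamma_1]$-modules. Let $g$ be in its source, after extension of scalars to
$\KK$. By Lemma \ref{inverse}, the restriction of $g$ to $\TT$ is within
$C\|Mg\|$ of an element $g'$ of $\mathcal{Z}$. Moreover
$|\ell_j(g')|\leq C\max(\|Mg\|,p^{-n}\|g\|)$. By (\ref{coercive}), the same bound
holds for $g$ on $\TT$. It also holds on the leaves: the value at a leaf can be
read off from the equation at the adjacent vertex, which carries no other leaf.

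For $n\geq n_0$ we thus have $\|Mg\|\geq p^{-c}\|g\|$, with $c$ a constant.
Proposition \ref{approx} provides a covering of $X_1$, of some degree $N$, and we
take for $X$ this covering cut along the $N$ edges above $e_0$.
\end{proof}

\section{Construction of the lattice: exact eigenfunctions}

We now close up the cut graphs of Proposition \ref{ports}, choosing the gluings so
that no obstruction survives except those coming from $\NN$. To \emph{glue} an
even port to an odd port with the same label is to replace them by one edge
joining their two vertices. A function on the glued graph gives a function on the
cut graph which has the same value at the two ports.

\subsection{A gluing lemma}

Consider a finite set of ports, each of which has a label and a parity. Let $Z$ be
a finite abelian $p$-group of length $\kappa$. For each port $\omega$, with label
$t$, suppose given a homomorphism $z\mapsto z_\omega$ from $Z$ to an abelian group
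$E_t$. Fix an integer $m'\geq1$, and write $\bar z_\omega$ for the class of
$z_\omega$ in $E_t/p^{m'}$.

\begin{lemm}\label{greedy}
Suppose that each label has equally many even and odd ports, and more than
$3\kappa$ of each. Then there are at most $\kappa$ disjoint pairs
$(\omega,\omega')$, each formed of two ports with the same label and opposite
parities, with the following property. Call the other ports free, and let
$z\in Z$ satisfy $z_\omega=z_{\omega'}$ for all the pairs. Then:
\begin{enumerate}
\item $z$ has the same value at all the free ports with a given label;
\item if $\bar z$ vanishes at the free ports, then it vanishes at all the ports.
\end{enumerate}
\end{lemm}

\begin{proof}
We choose the pairs one at a time, keeping (2) true. Let $Z'$ be the subgroup
defined by the pairs already chosen, and suppose that some $z\in Z'$ violates (1)
for the label $t$. Among the free ports with this label, there is then a port
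$\omega$ such that $z_{\omega'}\neq z_\omega$ for at least half of the ports
$\omega'$ of the opposite parity. Indeed, if $z$ takes two values on ports of one
parity, then one of these values will do. Otherwise $z$ is constant on each
parity, and the two constants differ. This leaves more than $\kappa$ candidates
for $\omega'$.

If adding the pair $(\omega,\omega')$ destroys (2), there is an element
$z^{\omega'}\in Z'$ whose class modulo $p^{m'}$ is non-zero at $\omega'$, and zero
at all the free ports other than $\omega$ and $\omega'$. None of the elements
$z^{\omega'}$ lies in the subgroup generated by the others, so this happens for at
most $\kappa$ candidates. We choose a different candidate. The new pair strictly
decreases $Z'$, so the process stops after at most $\kappa$ steps.
\end{proof}

\subsection{Removing the obstructions}

\begin{prop}\label{transversal}
For every $j\geq1$ there is $m\geq j$ with the following property. For all
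sufficiently large $n$, there is a labelled graph $X$ of level $n$, with no cut
edges and in which every label occurs, such that if $\|g\|\leq1$ and
$\|M_Xg\|\leq p^{-m-c}$, then on each connected component of $X$
\[ \|g-\lambda\xi\|\leq p^{-j}\qquad\text{for some }\lambda\in\NN. \]
\end{prop}

\begin{proof}
Let $c_1\geq0$ be an integer constant such that $\|\lambda\xi\|\leq p^{c_1}$
whenever $\|\xi\|\leq1$ and $\lambda$ satisfies the bound of Lemma \ref{rule}. Put
$m'=j+c_1+c$. Let $m$ exceed $m'$ by a sufficiently large constant, and let $n$ be
large in terms of $m$. For a cut graph $X$, write $Z_i(X)$ for the kernel of $M_X$
modulo $p^i$.

Let $\delta>0$. There are finitely many edge labels. By taking a disjoint union of
copies of the graphs of Proposition \ref{ports}, we obtain a cut graph $X'$ which
has exactly $N$ ports of each label and each parity, and which satisfies
$d_c(M_{X'})\leq\delta N$. We may take $N$ as large as we like.

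By (\ref{length}), the image of $Z_{m'}(X')$ modulo $p^{j+c_1}$ has length at most
$m'\delta N$. Its elements are therefore determined by their values on a set of at
most $m'\delta N$ vertices and leaves. Cut one edge at each vertex of this set
which does not already carry a port, and call the result $X''$. If an element of
$Z_{m'}(X'')$ vanishes at all the ports, then it defines an element of
$Z_{m'}(X')$ which vanishes on the chosen set. Hence
\begin{equation}\label{visible}
\text{an element of $Z_{m'}(X'')$ vanishing at all the ports is zero modulo
$p^{j+c_1}$.}
\end{equation}

Cutting one edge increases the length of $Z_{m+c}$ by at most
$(m+c)(2\dim W+\dim\lie)$. Indeed, the old group is cut out of the new one by the
equality of two port values and the vanishing of one component $J_e$. Let $Z$ be
the image of $Z_{m+c}(X'')$ modulo $p^m$. By (\ref{length}), its length $\kappa$
is at most $C(m+c)^2\delta N$. We choose $\delta$ so that $\kappa\leq N/4$.

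Apply Lemma \ref{greedy} to $Z$ and to the values at the ports, and glue the pairs
which it provides. At least $3N/4$ ports of each label and parity remain free. For
each vertex label $s$, add one new vertex with label $s$, and attach each of its
edges to a free port with the appropriate label and parity. This is possible for
$N$ large. The number of new vertices above $v$ which restrict to a given label of
$e$ is $|A_v/p^n|/|A_e/p^n|$, and this is the same for the two ends $v$ of $e$. So
for each label, equally many even and odd ports remain, and we glue them in any
way. The result is a labelled graph $X$ in which every label occurs. The values of
$\xi$ at the old vertices are left unchanged.

Let $g$ be as in the statement. It defines an element of $Z$ which has equal values
on the pairs. By (1) of Lemma \ref{greedy}, its value modulo $p^m$ at a free port
with label $t$ depends only on $t$; call it $\phi(t)$. The restrictions of $g$ to
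the stars of the new vertices show that $\phi$ satisfies the hypothesis of Lemma
\ref{rule}. Let $\lambda_t$ be given by that lemma. By the ultrametric inequality,
the $\lambda_t$ attached to the edges of a connected component of $X$ are all
within $O(p^{-m})$ of one of them, say $\lambda$. On each component put
\[ g'=p^{c_1}(g-\lambda\xi). \]
Then $\|g'\|\leq1$. Since $n$ is large, (\ref{error}) and (\ref{nullsol}) give
$\|M_Xg'\|\leq p^{-m-c}$. So $g'$ too defines an element of $Z$ with equal values
on the pairs. Its values at the free ports are $O(p^{-m})$, and hence are zero
modulo $p^{m'}$. By (2) of Lemma \ref{greedy}, the same is true at all the ports of
$X''$. Now (\ref{visible}) shows that $g'\equiv0$ modulo $p^{j+c_1}$ at the
vertices and leaves of $X''$. Each new vertex has replaced such a leaf, so
$\|g-\lambda\xi\|\leq p^{-j}$ on every component.
\end{proof}

\begin{theo}\label{exact}
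Under the hypotheses \textup{(H1)} and \textup{(H2)}, there are a lattice $\Gamma$
of $G$ and a $\Gamma$-equivariant function $\xi:\TT\to W$ such that $T\xi=a\xi$,
and such that one of the values of $\xi$ generates $W$ under $G$ and $a$.
\end{theo}

\begin{proof}
Fix an edge $e_0=(x_0,y_0)$ of $\TT$, and a generator $w$ of $W$ which is small
enough that $(w,w)\in A_{e_0}$. If $\lambda\in\NN$, then
$\ker\lambda^+\cap\ker\lambda^-$ is stable under $G$ and $a$. So the map
$\lambda\mapsto(\lambda^+w,\lambda^-w)$ is injective. We can therefore fix a space
$\Sigma$ of $W$-valued functions on $\{x_0,y_0\}$ such that the pairing
\begin{equation}\label{pairing}
\NN\times\Sigma\to\Qp,\qquad(\lambda,\sigma)\mapsto
\langle\lambda^+w,\sigma(x_0)\rangle+\langle\lambda^-w,\sigma(y_0)\rangle
\end{equation}
is perfect. Constants may now depend on $w$ and $\Sigma$.

Apply Proposition \ref{transversal}, with $j$ a large constant. Let $X$ be a
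connected component of the resulting graph which contains an edge labelled
$(w,w)$, and identify this edge with the image of $e_0$. Extend the elements of
$\Sigma$ by zero to $X$, and put
\[ \Phi(\eta,Y,\sigma)=(T_Y-a)(\xi+\eta)+\sigma . \]
Let $D$ be the derivative of $\Phi$ at $0$. Its transpose ${}^tD$ is made up of the
map (\ref{transpose}) and of the pairing with $\Sigma$.

Suppose that $\|g\|=1$ and $\|{}^tDg\|\leq p^{-m-c}$. Extending $g$ by zero to the
other components, we find $\lambda\in\NN$ with $\|g-\lambda\xi\|\leq p^{-j}$ on
$X$. Pair this with $\Sigma$. As $\xi$ is within $p^{-n}$ of $(w,w)$ on $e_0$ and
(\ref{pairing}) is perfect, we get $|\lambda|\leq Cp^{-j}$ for $n$ large. Then
$\|g\|\leq Cp^{-j}<1$, a contradiction. Hence $\|{}^tDg\|\geq p^{-m-c}\|g\|$ for
all $g$, and $D$ has a right inverse $D'$ of norm at most $p^{m+c}$. This bound
does not depend on $n$.

By (\ref{error}), $\|\Phi(0)\|\leq Cp^{-n}$. Write $\Phi=\Phi(0)+D+R$. On a small
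ball of radius $\varepsilon$, the map $R$ is Lipschitz with constant
$C\varepsilon$, whatever the graph, because it is given by the same local formula
at each vertex and we use supremum norms. For $n$ large, the map
$z\mapsto-D'(\Phi(0)+R(z))$ is therefore a contraction of the ball of radius
$Cp^{m+c-n}$. Its fixed point $(\eta,Y,\sigma)$ satisfies $\Phi=0$.

Put $\xi'=\xi+\eta$, so that $(T_Y-a)\xi'=-\sigma$. By Lemma \ref{riemann},
$\sigma$ is orthogonal to $\lambda\xi'$ for every $\lambda\in\NN$. For $n$ large,
$\xi'$ is so close to $(w,w)$ on $e_0$ that this forces $\sigma=0$, by
(\ref{pairing}). For the same reason $\xi'(x_0)$ generates $W$, this being an open
condition. Lemma \ref{deform} completes the proof.
\end{proof}

\subsection{Application to the representations $\Pi_{k,a_p}$}

\begin{coro}\label{cor1}
Let $(W_i,a_i)$ be a finite family, where the $W_i$ are non-trivial weights and
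$a_i\in\Qpbar$. All the representations $W_i\otimes\pi_{a_i}$ have a $G$-invariant
norm if and only if there is a lattice $\Gamma$ such that each $a_i$ is an
eigenvalue of $T$ on $S_{W_i}(\Gamma)$.
\end{coro}

\begin{proof}
We work over a finite extension $L$ of $\Qp$ over which everything is defined. Each
$W_i$ is self-dual. So the linear forms on $W_i\otimes\pi_{a_i}$ are the functions
$\xi:\TT\to W_i$ with $T\xi=a_i\xi$.

Suppose that the norms exist. A linear form which is continuous for an invariant
norm is a bounded function, and these forms separate points by the Hahn--Banach
theorem. Hence $W_i$, viewed over $\Qp$ with $a=a_i$, satisfies (H1). Choose a
simple $\Qp[G,a]$-submodule $W_i'$ of $W_i$. It is a direct summand, since $W_i$ is
the sum of the multiples of $W_i'$ by elements of $L$. So $W_i'$ satisfies (H1).
Let $W$ be the direct sum of representatives of the isomorphism classes of the
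$W_i'$. It satisfies (H1), and it satisfies (H2) because it is semisimple and
multiplicity free. Let $\Gamma$ and $\xi$ be given by Theorem \ref{exact}. The
image of $\xi$ under $W\to W_i'\subset W_i$ is an element of $S_{W_i}(\Gamma)$ with
eigenvalue $a_i$. It is non-zero because a value of $\xi$ generates $W$.

Conversely, a $\Gamma$-equivariant eigenfunction is bounded. The supremum over the
eigenfunctions of norm at most $1$ is then a non-zero invariant seminorm on
$W_i\otimes\pi_{a_i}$. The natural action of $\GL_2(F)$ preserves boundedness, so
the kernel of this seminorm is stable under $\GL_2(F)$. As $W_i$ is an absolutely
irreducible $\lie$-module, the kernel is $W_i\otimes\pi'$ for a proper
subrepresentation $\pi'$ of $\pi_{a_i}$. Now $\pi_{a_i}$ is irreducible unless
$a_i=\pm(q+1)$, in which case its only non-zero proper subrepresentation has
codimension one. Since $W_i$ has no invariant norm, $\pi'=0$.
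\end{proof}

\begin{coro}\label{cor2}
Given finitely many pairs $(k,a_p)$ with $k\geq3$ and $a_p\in\Zpbar$, there is a
lattice $\Gamma$ of $\SL_2(\Qp)$ such that each $a_p$ is an eigenvalue of $T_p$ on
$S_k(\Gamma)$. For the pairs with $\val(a_p)>0$ and $a_p^2\neq4p^{k-1}$, the
representation $\Pi(V_{k,a_p})$ embeds in the continuous functions on
$\Gamma\backslash\GL_2(\Qp)/p^{\ZZ}$.
\end{coro}

\begin{proof}
We have $\Pi_{k,a_p}=\Sym^{k-2}\otimes|\det|^{(k-2)/2}\otimes\pi_a$ with
$a_p=p^{(k-2)/2}a$. This representation has an invariant norm for every
$a_p\in\Zpbar$. If $a_p$ is a unit, it lies in a continuous principal series
induced from a unitary character. If $\val(a_p)>0$ and $a_p^2\neq4p^{k-1}$, its
universal unitary completion $\Pi(V_{k,a_p})$ is non-zero, admissible and
topologically irreducible by \cite{BB10}. If $a_p^2=4p^{k-1}$, it is the space of
locally algebraic vectors of the unitary Banach representation attached to
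$V_{k,a_p}$ (see \cite{CDP}). In all cases we get a non-zero invariant seminorm,
which is a norm by the end of the previous proof. Corollary \ref{cor1} gives the
first assertion.

An eigenvector $\xi$ is a $\Gamma$-invariant linear form on $\Pi_{k,a_p}$. The map
$w\mapsto(\gamma\mapsto\xi(\gamma w))$ is non-zero and equivariant, with values in
the continuous functions on the compact space
$\Gamma\backslash\GL_2(\Qp)/p^{\ZZ}$. It extends to the universal unitary
completion, and the extension is injective when that completion is topologically
irreducible.
\end{proof}

\begin{rema}
In particular, the values $a_p=\pm2p^{(k-1)/2}$, for which Frobenius is not
semisimple, occur in every weight $k\geq3$. For classical modular forms they are
conjectured never to occur (\cite{CE}). A proof of this must therefore use more
than the fact that the arithmetic groups involved are lattices. It is natural to
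ask whether every irreducible admissible unitary Banach representation of
$\mathrm{PGL}_2(\Qp)$ without smooth vectors is automorphic for some lattice. We
have not proved this: Lemma \ref{rule} uses the particular form of the equation
$T\xi=a\xi$.
\end{rema}

\end{document}
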